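\documentclass[12pt]{article}

\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newenvironment{proof}{\paragraph{\it Proof.}}{$\square$\vskip0.4cm}
\newenvironment{remark}{\paragraph{\it Remark.}}{\vskip0.4cm}

\newcommand{\nc}{\newcommand}
\nc{\g}{{\mathfrak g}}
\nc{\h}{{\mathfrak h}}
\nc{\gl}{\mathfrak{gl}}
\nc{\fsl}{\mathfrak{sl}}
\nc{\fS}{{\mathfrak S}}
\nc{\fJ}{{\mathfrak J}}
\nc{\fM}{{\mathfrak M}}
\nc{\rmG}{{\rm G}}
\nc{\SL}{{\rm SL}}
\nc{\F}{{\mathbb F}}
\nc{\C}{{\mathbb C}}
\nc{\R}{{\mathbb R}}
\nc{\Q}{{\mathbb Q}}
\nc{\Z}{{\mathbb Z}}
\nc{\V}{{\mathbb V}}
\nc{\M}{{\mathbb M}}
\nc{\calM}{{\cal M}}
\nc{\vv}{{\mathbf v}}
\nc{\w}{{\mathbf w}}
\nc{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\covol}{covol}

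\begin{document}
\title{Integer solutions of moment map equations and of semistable systems of quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every representation $\V$ of a reductive group over $\Q$ we determine the exponent of growth of the number of integer zeros of the moment map on $\V\times\V^*$. We prove the Hardy--Littlewood formula for all fibres of the moment map under an explicit condition on the ideals of the Lie algebra, and show that this condition is sharp. For toric hyperk\"ahler varieties, ADHM spaces and quiver varieties, almost all Euler factors in the formula are given by the Poincar\'e polynomial of the quotient. The proofs rest on a mean value estimate valid for an arbitrary, possibly very singular, system of quadratic forms. It also gives the Hardy--Littlewood formula for every semistable system of $R$ quadratic forms in more than $4R$ variables, a range recently reached for smooth systems by Kim and Yeon.
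\end{abstract}

Let $\rmG$ be a connected reductive group over $\Q$ with Lie algebra $\g$. Let $\V$ be a representation of $\rmG$ over $\Q$, with derivative $\varrho:\g\to\gl(\V)$. On $\M=\V\times\V^*$ we have the moment map
$$\mu:\M\to\g^*,\qquad \langle\mu(v,w),X\rangle=\langle\varrho(X)v,w\rangle .$$
Hausel \cite{hausel} showed that the number of solutions of $\mu=\xi$ over a finite field is a Fourier transform of the function $X\mapsto|\ker\varrho(X)|$, and computed from this the Betti numbers of many symplectic quotients $\mu^{-1}(\xi)/\!/\rmG$. Here we count the solutions of the same equations over $\Z$.

Fix bases of $\V$, $\V^*$ and $\g$ in which $\mu$ has integer coefficients. Let $N_\xi(T)$ be the number of integer solutions of $\mu=\xi$ with all coordinates in $[-T,T]$. The probabilistic expectation is that $N_0(T)$ has order $T^{\dim\M-2\dim\g}$. We measure the failure of this expectation by the integer
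\begin{equation}\label{defect}
D=\max_{\h}\,\bigl(2\dim\h-\codim\V_\C^{\h}\bigr)\ \ge 0,
\end{equation}
where $\h$ runs through the ideals of $\g_\C$ and $\V_\C^\h$ is the subspace killed by $\h$. Call $\V$ {\em large} if $\codim\V_\C^\h>2\dim\h$ for every nonzero ideal $\h$. When $\g_\C$ is simple this says just that $\dim\V/\V^\g>2\dim\g$. Throughout $T\ge1$ and $\eps>0$, and implied constants never depend on $T$ or $\xi$.

\begin{theorem}\label{moment}
\begin{enumerate}
\item[(i)] For all $\rmG$ and $\V$, with $a=\dim\M-2\dim\g+D$, we have
$$T^{a}\ll N_0(T)\ll T^{a+\eps}.$$
The upper bound holds for every $N_\xi(T)$.
\item[(ii)] If $\V$ is large, there is $\delta>0$ such that for every $\phi\in C_c^\infty(\M_\R)$ and every integral $\xi$
$$\sum_{x\in\M_\Z,\ \mu(x)=\xi}\phi(x/T)=\bigl(\fS(\xi)\,\fJ_\phi(\xi/T^2)+O(T^{-\delta})\bigr)\,T^{\dim\M-2\dim\g}.$$
Here $\fS$ and $\fJ_\phi$ are the singular series and singular integral (\ref{singular}), and both converge absolutely.
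\item[(iii)] Suppose $\varrho$ is injective. Then $\V$ is large if and only if every proper linear subspace of $\M$ contains $o(T^{\dim\M-2\dim\g})$ of the points counted by $N_0(T)$.
\end{enumerate}
\end{theorem}

A moment map is a system of $R=\dim\g$ quadratic forms. For smooth systems the Hardy--Littlewood formula was proved by Birch \cite{birch} with about $2R^2$ variables, by Rydin Myerson \cite{myerson} with $9R$ variables, and by Kim and Yeon \cite{kim-yeon} with $4R+1$ variables. Rydin Myerson allows singularities if every form in the real pencil has rank above $8R$. Moment maps are usually far from meeting such hypotheses. For instance, a sum of $g$ commutators in $\fsl_n$ has $R=n^2-1$, while its pencil contains forms of rank $4g(n-1)$. For $\V=\g$, part (i) counts commuting pairs, a problem studied for matrices in \cite{bsw}; in that case Luo, Song and Zeng \cite{lsz} have a more precise result, namely an asymptotic formula.

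Our main proposition concerns an arbitrary system $F=(F_1,\dots,F_R)$ of quadratic forms in $m$ variables with integer coefficients. For $\phi\in C_c^\infty(\R^m)$, $X\in\R^R$ and $e(t)=e^{2\pi it}$ put
$$S(X)=\sum_{x\in\Z^m}\phi(x/T)\,e(X\cdot F(x)).$$
Fourier inversion on the torus $\R^R/\Z^R$ reads
\begin{equation}\label{fourier}
\sum_{F(x)=\xi}\phi(x/T)=\int_{[0,1]^R}S(X)\,e(-X\cdot\xi)\,dX .
\end{equation}

\begin{proposition}\label{main}
For every $\sigma>0$
$$\int_{[0,1]^R}|T^{-m}S(X)|^\sigma\,dX\ll T^{\lambda(\sigma)-2R+\eps},\qquad
\lambda(\sigma)=\max_W\Bigl(2\dim W-\frac\sigma2\rk W\Bigr),$$
where $W$ runs through the linear subspaces of $\R^R$.
\end{proposition}

We have to say what $\rk W$ is. Let $H(X)$ be the Hessian matrix of $X\cdot F$. It depends linearly on $X$ and is integral when $X$ is. Then
$$\rk W=\min\{\codim K+\codim K'\ :\ y^tH(X)x=0\mbox{ for all }X\in W,\ x\in K,\ y\in K'\},$$
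the minimum being over subspaces $K,K'\subset\R^m$. This is the non-commutative rank of the matrix space $H(W)$, see \cite{fortin}. Thus a form of small rank is weighed against the dimension of the subpencil in which it moves, and not against $R$.

The proof uses known ideas from the geometry of numbers. Theta sums are bounded by heights of lattices and then averaged, as is done for a single form in \cite{bghm}. The passage from vectors to lattices is the device of Eskin, Margulis and Mozes \cite{emm}, in the form used in \cite{kklm}. The count of cubes scale by scale is in the spirit of \cite{dfsu}. We claim no novelty for smooth systems, where our argument may overlap with that of \cite{kim-yeon}.

\begin{proof}
Write $s=\sigma/2$, $\lambda=\lambda(\sigma)\ge0$ and $\kappa=\lambda+sm-2R$. On $\R^{2m}=\R^m\times\R^m$ define
$$u(X)(h,z)=(h,z+H(X)h),\qquad g_T(h,z)=(h/T,Tz),$$
so that $g_Tu(X)=u(T^2X)g_T$. For a lattice $\Lambda\subset\R^{2m}$ let $\alpha(\Lambda)$ be the maximum of $1/\covol(\Delta)$ over all subgroups $\Delta\subset\Lambda$. The covolume is taken in the span of $\Delta$, and $\covol(0)=1$. Counting by successive minima shows that $\Lambda$ has $O(r^{2m}\alpha(\Lambda))$ points of length at most $r$, for $r\ge1$.

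Expand $|S(X)|^2$ as a sum over pairs $(x+h,x)$ and apply Poisson summation in $x$. For any $B>m$ this gives
\begin{equation}\label{weyl}
|S(X)|^2\ll T^m\sum_{|h|\ll T}\ \sum_{z\in\Z^m}\bigl(1+T|z+H(X)h|\bigr)^{-B}.
\end{equation}
With $B=2m+1$ the right side is $O(T^m\alpha(g_Tu(X)\Z^{2m}))$. So it suffices to prove
\begin{equation}\label{alpha}
\int_{[0,1]^R}\alpha(g_Tu(X)\Z^{2m})^s\,dX\ll T^{\kappa+\eps}.
\end{equation}

{\em Step 1: kernels.} Fix $0\le i\le2m$ and decompose $\bigwedge^i\R^{2m}=\bigoplus_jE_j$, where $g_T$ acts on $E_j$ by $T^j$. Here $|j|\le m$ and $j\equiv i\pmod 2$. Write $v^{(j)}$ for the components of a vector $v$, and put $\|v\|=\max_j|v^{(j)}|$. The operator $u(X)$ acts as $\exp N_X$, where $N_X$ is linear in $X$ and maps $E_j$ to $E_{j+2}$.

A nonzero decomposable vector $p\in E_j$ represents a subspace $K\times Z$ with $\dim Z-\dim K=j$. We have $N_Xp=0$ exactly when $H(X)K\subset Z$. The space $W$ of such $X$ satisfies $\rk W\le\codim K+\dim Z=m+j$. Therefore
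$$2\dim W\le\lambda+s(m+j)=:b_j .$$
It follows that there is $c>0$ with the following property. If $v$ is decomposable, $\|v\|=1$ and $\|v-v^{(j)}\|\le c$, then at most $b_j/2$ of the $R$ singular values of the map $X\mapsto N_Xv^{(j)}$ are smaller than $c$. Indeed, a limit of counterexamples with $c\to0$ would be a nonzero decomposable $p\in E_j$ whose space $W$ is too big.

{\em Step 2: one vector.} We claim that there are an integer $Q\ge2$ and a constant $C_0$ such that
\begin{equation}\label{vector}
\int_{[0,1]^R}|g_Tu(X)v|^{-s}\,dX\le C_0\,T^{\kappa+\eps}\,|v|^{-s}
\end{equation}
for all $T=Q^L$ with $L\ge1$, and all decomposable $v\ne0$. The constants $C_1$, $C_2$ and the implied constants in this step do not depend on $Q$, $L$ or $v$.

Put $v_k(X)=g_Q^ku(X)v$, and let $j_k(X)$ be the largest $j$ with $|v_k(X)^{(j)}|=\|v_k(X)\|$. The sequence $j_k(X)$ is non-decreasing in $k$, and $\|v_{k+1}\|\ge Q^{j_k}\|v_k\|$. Fix a sequence $j_{-1},\dots,j_L$, and let $\Omega\subset[0,1)^R$ be the set on which it occurs. On $\Omega$ we have
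\begin{equation}\label{growth}
|g_Tu(X)v|\gg Q^{j_0+\dots+j_{L-1}}|v| .
\end{equation}
Call $k\in\{0,\dots,L-1\}$ regular if $j_{k-1}=j_k=j_{k+1}$. The sequence jumps at most $m$ times, so at most $2m$ indices are not regular. If $k$ is regular and $j=j_k$, then comparing the components at the times $k-1$ and $k+1$ gives
\begin{equation}\label{dominant}
\|v_k(X)-v_k(X)^{(j)}\|\le Q^{-2}\|v_k(X)\|\qquad(X\in\Omega).
\end{equation}

Cut $[0,1)^R$ into cubes of side $Q^{-2k}$, said to be of level $k$. Let $k$ be regular, and let $X,X'\in\Omega$ lie in one cube of level $k$. Then $Y=Q^{2k}(X'-X)$ lies in $[-1,1]^R$ and $v_k(X')=u(Y)v_k(X)$. By (\ref{dominant}) at $X$,
$$v_k(X')^{(j+2)}=N_Yv_k(X)^{(j)}+O\bigl(Q^{-2}\|v_k(X)\|\bigr).$$
By (\ref{dominant}) at $X'$, the left side is also $O(Q^{-2}\|v_k(X)\|)$. Hence so is $N_Yv_k(X)^{(j)}$. Suppose $Q^{-2}\le c$ and keep $X$ fixed. By Step 1, $Y$ lies within $O(Q^{-2})$ of a fixed subspace of dimension at most $b_j/2$. Thus, inside each cube of level $k$, the set $\Omega$ meets at most $C_1Q^{b_{j_k}}$ cubes of level $k+1$, with $C_1\ge1$. For the other indices we use the trivial bound $Q^{2R}\le Q^{2R+b_{j_k}}$. Multiplying over $k$, we find that the measure of $\Omega$ is at most
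$$C_1^L\,Q^{4mR}\,T^{\kappa}\,Q^{s(j_0+\dots+j_{L-1})}.$$
There are at most $(2m+1)^{L+2}$ sequences. Together with (\ref{growth}), this bounds the integral in (\ref{vector}) by $C_2^LQ^{4mR}T^\kappa|v|^{-s}$. Taking $Q$ so large that also $C_2\le Q^\eps$ proves the claim.

{\em Step 3: lattices.} Choose $Q$ and $C_0$ that work for all $i$, and a power $P>1$ of $Q$ with $(2m+1)C_0\le P^\eps$. Let $\omega\ge1$ bound the norms of $g_Pu(Y)$ and of its inverse on all exterior powers, for $Y\in[0,1]^R$. Put $\eta=1/(2\omega)$ and
$$f(\Lambda)=\max_{\Delta\subset\Lambda}\frac{\eta^{i(2m-i)}}{\covol(\Delta)},\qquad i=\mbox{rank of }\Delta .$$
Then $f\asymp\alpha$. Given $\Lambda$, choose for each $i$ a subgroup $\Delta_i$ of rank $i$ and least covolume. Let $\tau=g_Pu(Y)$ with $Y\in[0,1]^R$. Suppose $f(\tau\Lambda)$ is attained at $\tau\Delta$, of rank $i$. We show that $\Delta=\Delta_i$.

Both subgroups are primitive. If they differ, then $\Delta\cap\Delta_i$ and $\Delta+\Delta_i$ have ranks $i-l$ and $i+l$ with $l\ge1$. The submodularity of covolumes \cite[Lemma 5.6]{emm} is the first inequality in
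$$\covol(\tau(\Delta\cap\Delta_i))\covol(\tau(\Delta+\Delta_i))\le\covol(\tau\Delta)\covol(\tau\Delta_i)\le\omega^2\covol(\tau\Delta)^2,$$
and the minimality of $\Delta_i$ gives the second. Hence $f(\tau\Lambda)^2\ge\eta^{-2l^2}\omega^{-2}f(\tau\Lambda)^2\ge4f(\tau\Lambda)^2$, which is absurd.

So only the $2m+1$ subgroups $\Delta_i$ matter, and (\ref{vector}) gives
$$\int_{[0,1]^R}f(g_Pu(Y)\Lambda)^s\,dY\le P^{\kappa+2\eps}f(\Lambda)^s .$$
Let $I_k=\int_{[0,1]^R}f(g_P^ku(X)\Z^{2m})^sdX$. The integrand is $\Z^R$-periodic. In $I_{k+1}$ we may therefore replace $X$ by $X+P^{-2k}Y$ and average over $Y$:
$$I_{k+1}=\iint f\bigl(g_Pu(Y)\,g_P^ku(X)\Z^{2m}\bigr)^s\,dY\,dX\le P^{\kappa+2\eps}I_k .$$
This proves (\ref{alpha}), with $2\eps$ for $\eps$, when $T$ is a power of $P$. Changing $T$ by a bounded factor changes $\alpha$ by a bounded factor, so it holds for all $T$.
\end{proof}

\section{Semistable systems of quadrics}

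In this section we assume that
\begin{equation}\label{hyp}
\rk W>4\dim W\quad\mbox{for every nonzero subspace }W\subset\R^R .
\end{equation}
In particular the $F_i$ are linearly independent. With $\sigma=4R/(4R+1)<1$ we have $\lambda(\sigma)=0$, so Proposition~\ref{main} gives
\begin{equation}\label{sub}
\int_{[0,1]^R}|T^{-m}S(X)|^\sigma\,dX\ll T^{-2R+\eps}.
\end{equation}
Because $\sigma<1$, any pointwise power saving will be enough to finish the circle method. For $0<\theta\le1/4$ let $\fM_\theta\subset\R^R/\Z^R$ consist of the points $b/q+Y/T^2$, where $b/q$ is in lowest terms, $q\le T^\theta$ and $|Y|_\infty\le T^\theta$. For large $T$ the boxes around different points $b/q$ are disjoint. We first show that
\begin{equation}\label{minor}
S(X)\ll T^{m-\beta}\quad\mbox{for }X\notin\fM_\theta,\qquad\mbox{where }\beta=\theta/(2m^2+7).
\end{equation}

Write $\|\cdot\|$ now for the distance to the nearest integer point, and suppose $|S(X)|\ge T^{m-\beta}$ with $T$ large. By (\ref{weyl}) there are $\gg T^{m-2\beta}$ vectors $|h|\ll T$ with $\|H(X)h\|\le T^{\beta-1}$. Fix an entry $H_{kl}$ of $H(X)$. After fixing the other coordinates of $h$ suitably, there remain $\gg T^{1-2\beta}$ admissible values of $h_l$. Two of them differ by some $1\le q\ll T^{2\beta}$, and then $t=\|qH_{kl}\|\le2T^{\beta-1}$. If $t>0$, the number of admissible values in one residue class modulo $q$ is
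$$\ll(1+Tt)(1+T^{\beta-1}/t)\ll T^{2\beta-1}/t .$$
Summing over the classes gives $t\ll T^{6\beta-2}$. Each coordinate of $X$ is a fixed rational linear combination of the $m^2$ entries $H_{kl}$. Hence $X$ lies within $O(T^{(2m^2+6)\beta-2})$ of a rational point with denominator $O(T^{2m^2\beta})$. So $X\in\fM_\theta$, and (\ref{minor}) follows.

Next put
$$G(b/q)=q^{-m}\sum_{x\bmod q}e(b\cdot F(x)/q),\qquad I(Y)=\int_{\R^m}\phi(x)\,e(Y\cdot F(x))\,dx .$$
On $\fM_{1/4}$, Poisson summation in residue classes modulo $q$ gives, for every $B$,
\begin{equation}\label{major}
T^{-m}S(b/q+Y/T^2)=G(b/q)I(Y)+O(T^{-B}).
\end{equation}
Indeed the nonzero frequencies have size at least $T^{3/4}$ while $|Y|_\infty\le T^{1/4}$, so integration by parts disposes of them. Inserting (\ref{major}) into (\ref{sub}) with $T=L^4$ yields
$$\sum_{q\le L}\sum_b|G(b/q)|^\sigma\cdot\int_{|Y|_\infty\le L}|I(Y)|^\sigma dY\ll L^\eps .$$
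The first factor is at least $1$. It does not depend on $\phi$, and the second factor is $\gg1$ for a weight with $I(0)\ne0$. So each factor is $O(L^\eps)$.

For $T=q^4$ the point $b/q$ lies in $\fM_{1/4}\setminus\fM_{1/8}$ once $q$ is large. The same holds for $Y/T^2$ when $T=|Y|_\infty^4$ is large. Thus (\ref{minor}) and (\ref{major}) give $G(b/q)\ll q^{-c}$ and $I(Y)\ll(1+|Y|)^{-c}$ for some $c>0$. Writing $|G|=|G|^\sigma|G|^{1-\sigma}$, and likewise for $I$, we see that the ranges $L<q\le2L$ and $L<|Y|_\infty\le2L$ contribute $O(L^{\eps-c(1-\sigma)})$ in absolute value to
\begin{equation}\label{singular}
\fS(\xi)=\sum_{b/q\in\Q^R/\Z^R}G(b/q)\,e(-b\cdot\xi/q),\qquad
\fJ_\phi(\zeta)=\int_{\R^R}I(Y)\,e(-Y\cdot\zeta)\,dY .
\end{equation}
So both converge absolutely, with a power saving in their tails. By (\ref{major}), the part of (\ref{fourier}) over $\fM_{1/4}$ is then $(\fS(\xi)\fJ_\phi(\xi/T^2)+O(T^{-\delta}))T^{m-2R}$ for some $\delta>0$. By (\ref{sub}) and (\ref{minor}), the rest is $O(T^{m-2R-\beta(1-\sigma)+\eps})$. We have proved

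\begin{theorem}\label{quadrics}
If (\ref{hyp}) holds, there is $\delta=\delta(m,R)>0$ such that, uniformly in $\xi\in\Z^R$,
$$\sum_{F(x)=\xi}\phi(x/T)=\fS(\xi)\,\fJ_\phi(\xi/T^2)\,T^{m-2R}+O(T^{m-2R-\delta}).$$
\end{theorem}

Absolute convergence gives the two factors their usual meaning, as in \cite{birch}. The function $\fJ_\phi$ is the continuous density of the measure $F_*(\phi\,dx)$, and
$$\fS(\xi)=\prod_p\sigma_p,\qquad\sigma_p=\lim_{k\to\infty}p^{k(R-m)}\,\#\{x\bmod p^k:F(x)\equiv\xi\}.$$
The series is positive if $F=\xi$ has a nonsingular solution over every $\Z_p$. We have $\fJ_\phi(\zeta)>0$ if $\phi\ge0$ is positive at a nonsingular real solution of $F=\zeta$.

Call $F$ {\em semistable} if $0$ is not in the closure of its orbit under $\SL_R(\C)\times\SL_m(\C)$. Such a system satisfies\footnote{The argument follows the proof in \cite{blasiak} that a tensor of small slice rank is unstable.}
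$$\rk W\ge\frac mR\dim W .$$
To see this, let $K,K'$ realise $r=\rk W$. Choose a basis $e_k$ of $\R^m$ adapted to both, and let $u_k\in\{0,1,2\}$ count those of $K,K'$ that do not contain $e_k$. Then $\sum u_k=r$. Choose a basis $X_i$ of $\R^R$ adapted to $W$, and put $w_i=2$ if $X_i\in W$ and $w_i=0$ otherwise. If $e_k^tH(X_i)e_l\ne0$ then $u_k+u_l\ge w_i$, by the symmetry of $H(X_i)$. Were $r/m<\dim W/R$, every nonzero coefficient of $F$ would have
$$(u_k-r/m)+(u_l-r/m)-(w_i-2\dim W/R)>0,$$
and a one-parameter subgroup of $\SL_R\times\SL_m$ would contract $F$ to $0$. This gives

\begin{corollary}\label{semistable}
The formula of Theorem~\ref{quadrics} holds for every semistable system of $R$ quadratic forms in $m>4R$ variables.
\end{corollary}

The form $x_1x_2-x_3x_4$, with $\asymp T^2\log T$ zeros, shows that $m=4R$ cannot be allowed. Smooth complete intersections are semistable because their discriminant does not vanish, so we recover a smoothly weighted form of the theorem of \cite{kim-yeon}.

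Semistability is often forced by symmetry. By Kempf's theorem \cite{kempf}, an unstable vector fixed by a reductive subgroup is contracted to $0$ by a one-parameter subgroup centralising that subgroup. Take for example the Gram matrix of $k$ vectors in a nondegenerate quadratic space of dimension $r\ge3$. The group ${\rm SO}_r\times\SL_k$ acts irreducibly on both source and target, so the system is semistable. The inequality $m>4R$ becomes $r>2k+2$, the classical range of absolute convergence in the Siegel--Weil formula \cite{weil}.

As a second example take $x_1^2+\dots+x_5^2$ on $n\times n$ matrices, with $n\ge3$. A one-parameter subgroup centralising ${\rm SO}_5\times{\rm PGL}_n$ has weights $u_0,u_1$ on the scalar and traceless parts of the source, and weights $w_0,w_1$ on those of the target. For it to contract $F$ we need $2u_0>w_0$ and $2u_1>w_1$, since the square of a traceless matrix need not be scalar. This contradicts $u_0+(n^2-1)u_1=w_0+(n^2-1)w_1=0$. So the Hardy--Littlewood formula holds for sums of five squares of matrices of any size $n\ge3$.

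\section{Moment maps of reductive groups}

The maximum in Proposition~\ref{main} runs over all subspaces of $\g$. For a moment map it is controlled by the ideals.\footnote{Bounding slice ranks by Hilbert--Schmidt norms in a well chosen metric is an idea from the theory of $G$-stable rank \cite{derksen}; the metric is found by minimising a function of Kempf--Ness type.}

\begin{proposition}\label{ideals}
Let $U$ be a representation of a connected complex reductive group with Lie algebra $\g$, and let $\gamma>0$. If $W\subset\g$ and $K,Z\subset U$ are subspaces with $WK\subset Z$, then
$$\gamma\dim W-\codim K-\dim Z\le\max_\h\,(\gamma\dim\h-\codim U^\h),$$
where $\h$ runs through the ideals of $\g$.
\end{proposition}

\begin{proof}
Write $U=\bigoplus U_l$ with $U_l$ irreducible of dimension $n_l$, and let $\varrho_l$ be the action on $U_l$. The pairs $(K,Z)$ of the given dimensions with $WK\subset Z$ form a projective variety, on which the torus rescaling the $U_l$ acts. Passing to a fixed point, we may assume $K=\bigoplus K_l$ and $Z=\bigoplus Z_l$. We may then discard the trivial summands.

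Fix Hermitian metrics on $\g$ and on the $U_l$ that are invariant under a maximal compact subgroup. Let $\cal C$ be the $*$-algebra of endomorphisms of $\g$ commuting with the adjoint action. Define $B_l\in{\cal C}$ by $\langle B_lX,X\rangle=\|\varrho_l(X)\|^2$, using the Hilbert--Schmidt norm. Each positive definite $A\in{\cal C}$ gives a new invariant metric $\langle A^{-1}\cdot,\cdot\rangle$ on $\g$. Let $(X_k)$ be an orthonormal basis for it that extends a basis of $W$. By Schur's lemma
$$\sum_k\varrho_l(X_k)^*\varrho_l(X_k)=\sum_k\varrho_l(X_k)\varrho_l(X_k)^*=c_l\,{\rm Id},\qquad c_l=\tr(AB_l)/n_l .$$
Write $\pi$ for orthogonal projections. For $X\in W$ we have
$$\|\varrho_l(X)\|^2\le\|\varrho_l(X)\pi_{K_l^\perp}\|^2+\|\pi_{Z_l}\varrho_l(X)\|^2 .$$
Summing over the $X_k$ in $W$ gives $\sum_{X_k\in W}\|\varrho_l(X_k)\|^2\le c_l(\codim K_l+\dim Z_l)$. Put $\Gamma=\sum_lB_l/c_l-\gamma A^{-1}$. Dividing by $c_l$ and summing over $l$, we get
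\begin{equation}\label{casimir}
\gamma\dim W-\codim K-\dim Z\le-\sum_{X_k\in W}\langle\Gamma X_k,X_k\rangle .
\end{equation}
In the new metric, the right side is the trace of the compression to $W$ of the self-adjoint operator $-A\Gamma$. So it is at most the sum of the positive eigenvalues of $-A\Gamma$.

Now fix $L>1$ and choose $A\in{\cal C}$ with $1\le A\le L$ that minimises
$$\sum_ln_l\log\tr(AB_l)-\gamma\log\det A .$$
The gradient of this function is $\Gamma$. Conjugating $A$ by unitary elements of $\cal C$ shows that $\Gamma$ commutes with $A$. Varying $A$ on one eigenspace shows that $\Gamma\ge0$ where the eigenvalue of $A$ is less than $L$, and $\Gamma\le0$ where it is greater than $1$.

Put $\ell=L^{1/(\dim\g+1)}$. Some interval $(t,t\ell)\subset[1,L]$ contains no eigenvalue of $A$. Let $\h_L$ be the sum of the eigenspaces of $A$ with eigenvalue at least $t\ell$; it is an ideal. The operator $-A\Gamma$ is $\ge0$ on $\h_L$ and $\le0$ on its orthogonal complement. So (\ref{casimir}) is at most
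$$-\tr(A\Gamma\pi_{\h_L})=\gamma\dim\h_L-\sum_ln_l\,\frac{\tr(A\pi_{\h_L}B_l)}{\tr(AB_l)} .$$
Let $L\to\infty$ along a sequence for which $\h_L$ converges to an ideal $\h$. All the fractions are non-negative. If $\h$ acts non-trivially on $U_l$, then $\tr(A\pi_{\h_L}B_l)\gg t\ell$ and $\tr(A(1-\pi_{\h_L})B_l)\ll t$, so the fraction tends to $1$. The dimensions of these $U_l$ add up to $\codim U^\h$, which proves the proposition.
\end{proof}

We can now prove Theorem~\ref{moment}. Take $F=\mu$, so that $m=\dim\M$ and $R=\dim\g$. The Hessian of $\langle\mu,X\rangle$ is the bilinear form $(x,y)\mapsto\Omega(Xx,y)$, where $\Omega$ is the symplectic form. It vanishes on $K\times K'$ exactly when $X$ maps $K$ into the $\Omega$-orthogonal of $K'$. Since $\codim\M^\h=2\codim\V^\h$, Proposition~\ref{ideals} for $U=\M_\C$ gives
\begin{equation}\label{compare}
\gamma\dim W-\rk W\le\max_\h\,(\gamma\dim\h-2\codim\V_\C^\h)
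\end{equation}
for every real subspace $W$. With $\gamma=4$ this says $\lambda(1)\le D$. The upper bound in (i) follows from (\ref{fourier}) and Proposition~\ref{main}, applied to a weight $\phi\ge0$ that is at least $1$ on $[-1,1]^m$.

If $\V$ is large, the right side of (\ref{compare}) is zero for some $\gamma>4$. Then (\ref{hyp}) holds, and (ii) is a case of Theorem~\ref{quadrics}.

For the lower bound, note that $\V^{\h+\h'}=\V^\h\cap\V^{\h'}$ and $\V^{\h\cap\h'}\supset\V^\h+\V^{\h'}$. Hence the sum of two ideals attaining the maximum (\ref{defect}) attains it too. So there is a largest such ideal $\h$. Being stable under all automorphisms of $\C$, it is defined over $\Q$. If $w\in(\V^*)^\h$, then $\mu(v,w)$ lies in $(\g/\h)^*$ for every $v$. Fix an integral $w$ of this kind with $|w|_\infty\le T$. The linear map $v\mapsto\mu(v,w)$ takes $O(T^{2\dim\g/\h})$ values on the integer points with $|v|_\infty\le T/2$. Differences of points in its most populous fibre give $\gg T^{\dim\V-2\dim\g/\h}$ zeros with $|v|_\infty\le T$. Summing over $w$, we find
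$$\gg T^{\dim\V+\dim\V^\h-2\dim\g/\h}=T^a$$
zeros of $\mu$ inside the subspace $\V\times(\V^*)^\h$. This completes (i).

If $\V$ is not large, this ideal $\h$ is nonzero. For injective $\varrho$ the subspace $\V\times(\V^*)^\h$ is then proper, which proves one half of (iii). Conversely, let $\V$ be large. The integer points of a proper subspace lie in a rational hyperplane. Restricting $F$ to that hyperplane lowers each $\rk W$ by at most $2$. So the restricted system has $\lambda(1)\le1/2$, and by Proposition~\ref{main} it has $O(T^{m-2R-1/2+\eps})$ zeros in the box. The proof of Theorem~\ref{moment} is complete.

For a semisimple $\g$ and $\V=\g^{\oplus g}$ we have $\codim\V^\h=g\dim\h$. Identifying $\g$ with $\g^*$, we obtain

\begin{corollary}
Let $\g_\Z$ be a Lie ring that is a lattice in a nonzero semisimple Lie algebra over $\Q$. The Hardy--Littlewood formula holds for the equation
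$$[x_1,y_1]+\dots+[x_g,y_g]=\xi$$
in $\g_\Z$, uniformly in $\xi$, whenever $g\ge3$. For $g=2$ and $\xi=0$ the number of solutions of height at most $T$ is $T^{2\dim\g+o(1)}$.
\end{corollary}

\section{Toric hyperk\"ahler varieties}

Let $\rmG$ be the split torus of rank $d$, acting on $\V=\Q^n$ with weights $a_1,\dots,a_n$ that span $\Q^d$. The moment map equation is $\sum_iv_iw_ia_i=\xi$. Following \cite{hausel}, let $L(A)$ be the intersection lattice of the hyperplanes $a_i^\perp\subset\g$, and let $ca(U)$ be the number of $a_i$ vanishing on $U$. Every subspace of $\g$ is an ideal. It can be enlarged to a member of $L(A)$ without changing its fixed vectors, so (\ref{defect}) is a maximum over $L(A)$.

Suppose moreover that the configuration is unimodular and that $\xi$ is nonzero on every nonzero member of $L(A)$. For almost all $p$ the torus acts freely on $\mu^{-1}(\xi)$ over $\F_p$, and $\mu$ is smooth along this fibre. The quotient $\calM$ is the toric hyperk\"ahler variety. By Hensel's lemma and Lang's theorem
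\begin{equation}\label{euler}
\sigma_p=\frac{|\rmG(\F_p)|}{p^{\dim\rmG}}\cdot\frac{|\calM(\F_p)|}{p^{\dim\calM}} .
\end{equation}
By \cite{hausel} the last factor is the Poincar\'e polynomial $P_t(\calM)$ at $t^2=1/p$. Theorem~\ref{moment} therefore gives

\begin{corollary}
For every configuration, $N_0(T)=T^{a+o(1)}$ with
$$a=n+\max_{U\in L(A)}\bigl(ca(U)-2\codim U\bigr).$$
If only $U=0$ attains the maximum, the Hardy--Littlewood formula holds for all $\xi$. For unimodular configurations and generic $\xi$, almost all of its Euler factors equal $(1-1/p)^d\,P_{p^{-1/2}}(\calM)$.
\end{corollary}

\section{Quiver varieties and ADHM spaces}

Take a quiver with dimension vectors $\vv,\w$, where all $\vv_i>0$. Adjoin a vertex $\infty$ with $\vv_\infty=1$, joined to each vertex $i$ by $\w_i$ edges. Nakajima's space $\V_{\vv,\w}$ is the space of representations of this enlarged quiver, and $\rmG=\prod_{i\ne\infty}{\rm GL}(\vv_i)$.

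For a set $E$ of edges, let $U_E\subset\V_{\vv,\w}$ consist of the representations in which every edge outside $E$ is zero, except that a loop outside $E$ may be any scalar. Every fixed space $\V^\h$ is of this form. Let ${\cal V}(E)$ be the set of endpoints of edges in $E$, let $c(E)$ be the number of components of the graph $({\cal V}(E),E)$, and let $l(E)$ be the number of loops outside $E$. The image of $\g$ in $\gl(U_E)$ has dimension $\sum_{i\in{\cal V}(E)}\vv_i^2-c(E)$. So the largest value of $\dim\V^\h-2\dim\g/\h$ is the largest value of
$$\chi(E)=\sum_{(i,j)\in E}\vv_i\vv_j+l(E)-2\sum_{i\in{\cal V}(E)}\vv_i^2+2c(E).$$
When $\xi$ is the identity at every vertex, the quotient is the affine quiver variety $\calM(\vv,\w)$. Formula (\ref{euler}) again holds for almost all $p$, and its last factor is again the Poincar\'e polynomial, which is given by the generating function of \cite{hausel}. We arrive at

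\begin{theorem}
For every quiver and all $\vv,\w$ as above, $N_0(T)=T^{a+o(1)}$ with
$$a=\dim\V_{\vv,\w}+\max_E\chi(E).$$
Suppose that the enlarged quiver is connected, and that $U_E=\V_{\vv,\w}$ for every $E$ attaining the maximum. Then the Hardy--Littlewood formula holds for all $\xi$. When $\xi$ is the identity at every vertex, for almost all $p$
$$\sigma_p=P_{p^{-1/2}}(\calM(\vv,\w))\,\prod_{i\ne\infty}\prod_{j=1}^{\vv_i}(1-p^{-j}).$$
\end{theorem}

\begin{remark}
For one vertex with one loop, $\vv=n$ and $\w=k$, the equation is the ADHM equation $[A,B]+IJ=\xi$. The exponent is
$$a=n^2+nk+\max\bigl(1,\,n(k-n)\bigr).$$
At $k=0$ this is the exponent $n^2+1$ of commuting matrices. The representation is large exactly when $n(k-n)>1$. In that range the main term has order $T^{2nk}$, and for $\xi={\rm Id}$ its Euler factors record the Betti numbers of the twisted ADHM space. The singular series is then positive, since $A=B=0$, $I=({\rm Id},0)$, $J=I^t$ is a nonsingular integer solution.

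Two things are not proved here. When $\V$ is not large we obtain the exponent of $N_0(T)$, but neither the power of $\log T$ nor a leading constant, and for $\xi\ne0$ we obtain only an upper bound. Also, we count points of $\mu^{-1}(\xi)$ and not their orbits under $\rmG(\Z)$. Counting integral points on the quotient itself would require our estimates uniformly in the cusps of $\rmG(\Z)\backslash\rmG(\R)$.
\end{remark}

\end{document}
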